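\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{prob}{Problem}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\newcommand{\Def}[1]{\textbf{#1}}

\keywords{mixed volumes, B\'ezout inequality, anti-blocking bodies, Loomis--Whitney inequality, uniform covers}

\begin{document}

\title{The sharp B\'ezout inequality for mixed volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
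We determine the best constant in the B\'ezout-type inequality for mixed volumes of arbitrary convex bodies, in every dimension, for any number of bodies and any multiplicities. The proof compares mixed volumes with the coordinate projections of a single anti-blocking body. The same comparison extends the uniform cover inequalities of Bollob\'as and Thomason to mixed volumes.
\end{abstract}

\section{Introduction and results}\label{sec:intro}

This note solves the following problem on mixed volumes. Soprunov and Zvavitch \cite{SZ} raised it for $a_1=\dots=a_r=1$, and the version with multiplicities goes back to Xiao \cite{Xiao}.

\begin{prob}\label{prob:bezout}
Let $r\ge2$ and let $a_1,\dots,a_r$ be positive integers with $m=a_1+\dots+a_r\le n$. Find the smallest $c$ such that all convex bodies $L_1,\dots,L_r,D\subset\RR^n$ satisfy
\begin{equation}\label{eq:problem}
V_n(L_1[a_1],\dots,L_r[a_r],D[n-m])\,\vol(D)^{r-1}\ \le\ c\,\prod_{j=1}^r V_n(L_j[a_j],D[n-a_j]).
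\end{equation}
\end{prob}

The name of the inequality comes from the case where $D$ is a simplex and all $a_j=1$. Then it holds with $c=1$ and expresses B\'ezout's theorem. For general $D$ and $a_j=1$, it was shown in \cite{SZ} that $r^r/r!$ is the best constant when the $L_j$ are zonoids, and that $c\le n^rr^r/r!$ for all bodies. Brazitikos, Giannopoulos and Liakopoulos \cite{BGL} gave the dimension-free bound $2^{2^{r-1}-1}$. For arbitrary multiplicities, Xiao \cite{Xiao} deduced $c\le\prod_j\binom n{a_j}/\max_j\binom n{a_j}$ from the reverse Khovanskii--Teissier inequality \cite{LX}. The algebraic form of that inequality, due to Jiang and Li \cite{JL}, gives the sharp constant for $r=2$ and, by iteration, the bound $m!/(a_1!\cdots a_r!)$. To our knowledge this is the best earlier bound.

A compact convex set $A\subset\RR^n_+$ is \Def{anti-blocking} if $x\in A$ and $0\le y\le x$ (coordinatewise) imply $y\in A$. For such a set, every coordinate projection is also a coordinate section. We refer to \cite{ASS} for the geometry of this class.

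Our main result is the following. It also allows different bodies within each group, and arbitrary reference bodies.

\begin{thm}\label{thm:main}
Let $r,a_1,\dots,a_r,m$ be as in Problem \ref{prob:bezout}. Let $\cK_j$ be an $a_j$-tuple and $\cC$ an $(n-m)$-tuple of compact convex sets in $\RR^n$, and let $D$ be a convex body. Then
\begin{equation}\label{eq:main}
V_n(\cK_1,\dots,\cK_r,\cC)\,V_n(D[m],\cC)^{r-1}\ \le\ \frac{(m!)^{r-1}}{\prod_{j=1}^r(m-a_j)!}\ \prod_{j=1}^rV_n(\cK_j,D[m-a_j],\cC).
\end{equation}
For every $n$ and every choice of multiplicities, the constant in \eqref{eq:main} is the smallest constant in Problem \ref{prob:bezout}.
\end{thm}

For $a_1=\dots=a_r=1$ the constant is $r^r/r!$, so zonoids are already the worst case. In general it is at most $m^m/m!<e^m$, while the multinomial bound can be as large as $m!$. For three bodies taken twice each, the two constants are $75/2$ and $90$.

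Our use of anti-blocking bodies has a precedent in Sadovsky's proof of Godbersen's conjecture for locally anti-blocking bodies \cite{Sadovsky}, which builds on \cite{ASS}. There a mixed volume is bounded by volumes of coordinate projections of anti-blocking bodies. Since these projections are sections, a classical inequality then applies. In \cite{Sadovsky} the anti-blocking bodies are the pieces cut out by the orthants. Our bodies have no such pieces, so we construct an anti-blocking body from them, and we finish with an inequality of Loomis--Whitney type.

The construction is the content of the next lemma, which is proved in Section \ref{sec:model}. Write $P_E$ for the orthogonal projection onto $\RR^E=\operatorname{span}\{e_i:i\in E\}$, where $E\subseteq[n]$.

\begin{lem}\label{lem:model}
Let $K_1,\dots,K_n\subset\RR^n$ be compact convex sets with $V_n(K_1,\dots,K_n)>0$, and let $D$ be a convex body. For $E\subseteq[n]$ put
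\begin{equation}\label{eq:w}
w(E)=\frac{V_n\big(D[\,|E|\,],(K_i)_{i\notin E}\big)}{|E|!\;V_n(K_1,\dots,K_n)}.
\end{equation}
Then there is an anti-blocking body $A\subset\RR^n_+$ such that
\[
\vol_{|E|}(P_EA)\le w(E)\qquad\text{for all }E\subseteq[n],
\]
with equality for $E=[1],[2],\dots,[n]$.
\end{lem}

If $K_i=[0,e_i]$ for all $i$, then $w(E)=\vol_{|E|}(P_ED)$. So the lemma says that any $n$ convex sets of positive mixed volume can play the role of a coordinate system.

\section{Definitions and previous results}\label{sec:def}

We collect here the known results that we need, followed by one elementary lemma on anti-blocking bodies.

A \Def{convex body} is a compact convex set with non-empty interior. The \Def{mixed volume} $V_n$ is normalized by $V_n(K,\dots,K)=\vol(K)$, and $K[j]$ stands for $j$ copies of $K$. It is symmetric, translation invariant, Minkowski linear in each argument, and continuous in the Hausdorff metric. If $L_1,\dots,L_a$ lie in an $a$-dimensional subspace $H$, then
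\begin{equation}\label{eq:lowdim}
V_n(L_1,\dots,L_a,D[n-a])=\binom na^{-1}V_a(L_1,\dots,L_a)\,\vol_{n-a}(P_{H^\perp}D).
\end{equation}
These facts can be found in \cite[Chapter 5]{Schneider}.

Sets $E_1,\dots,E_r\subseteq[m]$ form an \Def{$s$-uniform cover} of $[m]$ if every element of $[m]$ lies in exactly $s$ of them. The following extension of the Loomis--Whitney inequality is due to Bollob\'as and Thomason \cite{BT}.

\begin{thm}\label{thm:BT}
If $E_1,\dots,E_r$ is an $s$-uniform cover of $[m]$ and $Q\subset\RR^m$ is a convex body, then
\[
\vol_m(Q)^s\le\prod_{j=1}^r\vol_{|E_j|}(P_{E_j}Q).
\]
\end{thm}

We also use Bernstein's theorem \cite{Bernstein}. Its exceptional coefficients lie in a proper subvariety defined over $\QQ$, so it may be stated as follows.

\begin{thm}\label{thm:BKK}
Let $Q_1,\dots,Q_n\subset\RR^n$ be lattice polytopes and let $\Omega$ be an algebraically closed field of characteristic zero. Let $g_i=\sum_{u\in Q_i\cap\ZZ^n}c_{i,u}x^u$, where the coefficients $c_{i,u}\in\Omega$ are algebraically independent over $\QQ$. Then the system $g_1=\dots=g_n=0$ has exactly $n!\,V_n(Q_1,\dots,Q_n)$ solutions in $(\Omega^*)^n$, and all of them are simple.
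\end{thm}

Put $\NN=\{0,1,2,\dots\}$ and $\NN^E=\NN^n\cap\RR^E$. A non-empty set $S\subset\NN^n$ is a \Def{down-set} if $\alpha\in S$, $\beta\in\NN^n$ and $\beta\le\alpha$ imply $\beta\in S$.

\begin{fact}\label{fact:count}
Let $S\subset\NN^n$ be a finite down-set and let $E\subseteq[n]$. Then $\conv S$ is anti-blocking, $P_E(\conv S)=\conv(S\cap\NN^E)$, and
\begin{equation}\label{eq:count}
\vol_{|E|}(P_E\conv S)\ \ge\ \#(S\cap\NN^E)-\sum_{i\in E}\#(S\cap\NN^{E\setminus\{i\}}).
\end{equation}
Also, every anti-blocking $Q\subset\RR^E_+$ satisfies $\vol_{|E|}(Q)\le\#(Q\cap\NN^E)$.
\end{fact}

\begin{proof}
We have $P_ES=S\cap\NN^E$, which gives the formula for the projection. In particular, if $x\in\conv S$ then $\conv S$ contains all the points $P_Ex$. Their convex hull is the box $\{y:0\le y\le x\}$, so $\conv S$ is anti-blocking.

If $\alpha\in S\cap\NN^E$ and $\alpha_i\ge1$ for all $i\in E$, then the cube $\alpha-[0,1]^E$ lies in $P_E\conv S$. These cubes have disjoint interiors, and \eqref{eq:count} follows. Finally, $Q$ is covered by the cubes $\beta+[0,1]^E$ with $\beta\in Q\cap\NN^E$.
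\end{proof}

The next lemma is the usual passage from a semigroup to its Newton--Okounkov body \cite{KK,LM}. For down-sets it has a short direct proof, which treats all coordinate subspaces at once.

\begin{lem}\label{lem:limit}
Let $S_1,S_2,\ldots\subset\NN^n$ be finite down-sets with $S_l+S_{l'}\subseteq S_{l+l'}$ for all $l,l'$. Suppose that real numbers $w(E)$ satisfy
\[
\limsup_{l\to\infty}\ l^{-|E|}\,\#(S_l\cap\NN^E)\le w(E)\qquad\text{for all }E\subseteq[n].
\]
Then there is an anti-blocking set $A$ with $\vol_{|E|}(P_EA)\le w(E)$ for all $E$, and with equality for each $E$ such that $l^{-|E|}\#(S_l\cap\NN^E)\to w(E)$.
\end{lem}

\begin{proof}
Let $A_p=\frac1p\conv S_p$. Fix $p$ and $E$, take $l>(n+1)p$, and put $l'=l-(n+1)p$. By Carath\'eodory's theorem, a lattice point $\beta\in l'P_EA_p$ can be written as
\[
\beta=\sum_{q=0}^n\lambda_q\alpha_q,\qquad\alpha_q\in S_p\cap\NN^E,\quad\lambda_q\ge0,\quad\sum_q\lambda_q=l'/p.
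\]
The point $\sum_q\lceil\lambda_q\rceil\alpha_q$ lies in $S_{l''}$, where $l''=p\sum_q\lceil\lambda_q\rceil\le l$. The sets $S_l$ increase with $l$ because $0\in S_1$, so this point lies in $S_l$. It dominates $\beta$, and hence $\beta\in S_l$. By Fact \ref{fact:count},
\[
(l')^{|E|}\vol_{|E|}(P_EA_p)\le\#(S_l\cap\NN^E).
\]
Letting $l\to\infty$ gives $\vol_{|E|}(P_EA_p)\le w(E)$ for all $p$ and $E$.

In particular, all the $A_p$ lie in the box $\prod_i[0,w(\{i\})]$. By Blaschke's selection theorem a subsequence converges to a compact convex set $A$. This set is anti-blocking and satisfies the same bounds. If $p^{-|E|}\#(S_p\cap\NN^E)\to w(E)$, then \eqref{eq:count} shows that $\vol_{|E|}(P_EA_p)\to w(E)$, since the subtracted terms are $O(p^{|E|-1})$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We now deduce Theorem \ref{thm:main} from Lemma \ref{lem:model}. We begin with the inequality and then give an example that attains it.

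\begin{proof}[Proof of the inequality in Theorem \ref{thm:main}]
List the sets in $(\cK_1,\dots,\cK_r,\cC)$ as $K_1,\dots,K_n$, and put $v=V_n(K_1,\dots,K_n)$. We may assume $v>0$, as otherwise the left side of \eqref{eq:main} vanishes.

Let $B_j\subset[m]$ be the set of positions occupied by $\cK_j$, and let $E_j=[m]\setminus B_j$. The sets $B_j$ partition $[m]$, so $E_1,\dots,E_r$ is an $(r-1)$-uniform cover of $[m]$. By \eqref{eq:w},
\[
w([m])=\frac{V_n(D[m],\cC)}{m!\,v},\qquad w(E_j)=\frac{V_n(\cK_j,D[m-a_j],\cC)}{(m-a_j)!\,v}.
\]
Let $A$ be the body given by Lemma \ref{lem:model}. Applying Theorem \ref{thm:BT} to $P_{[m]}A$, we get
\[
w([m])^{r-1}=\vol_m(P_{[m]}A)^{r-1}\le\prod_{j=1}^r\vol_{|E_j|}(P_{E_j}A)\le\prod_{j=1}^rw(E_j).
\]
Multiplying by $(m!)^{r-1}v^r$ gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of sharpness in Theorem \ref{thm:main}]
With $\cK_j=L_j[a_j]$ and $\cC=D[n-m]$, inequality \eqref{eq:main} becomes \eqref{eq:problem}. Keep the sets $B_j$ as above, and take
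\begin{equation}\label{eq:example}
D=\conv\big([0,1]^m\cup\{e_{m+1},\dots,e_n\}\big),\qquad L_j=[0,1]^{B_j}.
\end{equation}
Let $B\subseteq[m]$ have $a$ elements. The projection of $D$ along $\RR^B$ is obtained from a unit cube of dimension $m-a$ by forming $n-m$ successive pyramids of height one. Its volume is therefore $(m-a)!/(n-a)!$.

Since $\vol_m(\sum_j\lambda_jL_j)=\prod_j\lambda_j^{a_j}$, we have $V_m(L_1[a_1],\dots,L_r[a_r])=\prod_ja_j!/m!$. Formula \eqref{eq:lowdim} now gives
\begin{gather*}
\vol(D)=\frac{m!}{n!},\qquad V_n(L_j[a_j],D[n-a_j])=\frac{a_j!\,(m-a_j)!}{n!},\\
V_n(L_1[a_1],\dots,L_r[a_r],D[n-m])=\frac{\prod_ja_j!}{n!}.
\end{gather*}
Both sides of \eqref{eq:main} are thus equal to $(m!)^{r-1}(n!)^{-r}\prod_ja_j!$. The $L_j$ are limits of convex bodies, so by continuity no smaller constant works in Problem \ref{prob:bezout}.
\end{proof}

\section{Mixed volumes and anti-blocking bodies}\label{sec:model}

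This section contains the proof of Lemma \ref{lem:model} and a further consequence of it. The body $A$ will be a Newton--Okounkov body, built from Taylor expansions at all points of a generic fibre of a polynomial map.

Two ingredients of this construction have appeared before. Okounkov bodies attached to several points were used by Jiang and Li \cite{JL} for the case $r=2$. Differentiating with respect to a generic base point is a classical device \cite{EKL}, and Fulger and Lozovanu \cite{FL} showed that generic infinitesimal Okounkov bodies at a very general point are closed under decreasing coordinates. What we need is to control all coordinate projections of one such body simultaneously, and we give the argument in full.

Until the last step of the proof we assume that $K_1,\dots,K_n,D$ are full-dimensional lattice polytopes, with $0\in K_i$ for all $i$ and $0,e_1,\dots,e_n\in D$. Choose Laurent polynomials
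\[
f_i=\sum_{u\in K_i\cap\ZZ^n}c_{i,u}x^u,\qquad i=1,\dots,n,
\]
whose complex coefficients are algebraically independent over $\QQ$. We regard them as elements of the field $F=\CC(x_1,\dots,x_n)$. For $E\subseteq[n]$ let
\[
k_E=\CC(f_i:i\notin E)\subseteq F,\qquad k=k_\emptyset .
\]
Let $H_l\subset F$ be the complex span of all products of $l$ monomials $x^u$ with $u\in D\cap\ZZ^n$. Let $h_E(l)$ be the dimension over $k_E$ of the $k_E$-span of $H_l$. Since $1\in H_1$, the spaces $H_l$ increase with $l$.

We first express the numbers $w(E)$ in these terms.

\begin{lem}\label{lem:hilbert}
The elements $f_1,\dots,f_n$ are algebraically independent over $\CC$, and the degree $d=[F:k]$ is finite. There is $l_0$ such that $H_{l_0}$ spans $F$ over $k$. For every $E\subseteq[n]$,
\begin{equation}\label{eq:hilbert}
\lim_{l\to\infty}\frac{h_E(l)}{d\,l^{|E|}}=w(E).
\end{equation}
\end{lem}

\begin{proof}
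Let $t_1,\dots,t_n$ be indeterminates. Since $0\in K_i$, Theorem \ref{thm:BKK} applies to the system $f_i(x)=t_i$, $i\in[n]$, and shows that it has a solution over the algebraic closure of $\CC(t_1,\dots,t_n)$. A polynomial relation among the $f_i$ would therefore hold among the $t_i$, so there is none. It follows that $F/k$ is finite. Then $F=k[x_1,\dots,x_n]$, and as $1,x_1,\dots,x_n\in H_1$, the $k$-span of $H_l$ is $F$ for large $l$.

Fix $E$, and identify $k_E$ with $\CC(t_i:i\notin E)$. Let $X$ be the subscheme of the $n$-dimensional torus over $k_E$ defined by $f_i(x)=t_i$, $i\notin E$. Its coordinate ring is the $k_E$-span of $\CC[x_1^{\pm1},\dots,x_n^{\pm1}]$ in $F$, so $X$ is integral of dimension $|E|$.

The monomials $x^u$, $u\in D\cap\ZZ^n$, embed the torus into a projective space, because they include $1,x_1,\dots,x_n$. Let $Y$ be the closure of $X$ in this space. The Hilbert function of $Y$ is $h_E$, and so
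\[
h_E(l)=\deg Y\cdot\frac{l^{|E|}}{|E|!}+o(l^{|E|}).
\]
To compute the degree, pass to a sufficiently large algebraically closed field containing $k_E$. The scheme $Y$ stays reduced, since the characteristic is zero. Intersect it with $|E|$ hyperplanes whose coefficients are algebraically independent over $k_E$. By Bertini's theorem the intersection consists of $\deg Y$ distinct points, and they avoid the lower-dimensional set $Y\setminus X$.

These points are the solutions in the torus of the equations $f_i(x)=t_i$, $i\notin E$, together with $|E|$ equations whose Newton polytope is $D$. The coefficients of this system are algebraically independent over $\QQ$, so Theorem \ref{thm:BKK} gives
\[
\deg Y=n!\,V_n\big(D[\,|E|\,],(K_i)_{i\notin E}\big).
\]
For $E=\emptyset$ this says that $d=n!\,V_n(K_1,\dots,K_n)$, and \eqref{eq:hilbert} follows.
\end{proof}

Next we expand elements of $F$ in the coordinates $f_1,\dots,f_n$. The derivation $\partial_i=\partial/\partial f_i$ of $k$ extends uniquely to the finite separable extension $F$. The extensions commute, because their commutators are derivations vanishing on $k$. By the Leibniz rule,
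\[
\tau:F\to F[[z_1,\dots,z_n]],\qquad\tau(g)=\sum_{\alpha\in\NN^n}\frac{\partial^\alpha g}{\alpha!}\,z^\alpha,
\]
is a ring homomorphism. Let $W_l$ be the $k$-span of $\tau(H_l)$, where $k$ acts by multiplying coefficients. It is finite-dimensional over $k$, and $W_lW_{l'}\subseteq W_{l+l'}$.

We let $\partial_i$ act on a power series coefficient by coefficient, and put $\delta_i=\partial_i-\partial/\partial z_i$. From the definition of $\tau$ we see that $\delta_i\tau(g)=0$. Hence
\begin{equation}\label{eq:delta}
\delta_i\Big(\sum_qb_q\tau(g_q)\Big)=\sum_q(\partial_ib_q)\,\tau(g_q)\qquad\text{for }b_q\in k,\ g_q\in F,
\end{equation}
and in particular $\delta_iW_l\subseteq W_l$. Finally, let $\pi_E$ be the map that sets $z_i=0$ for all $i\notin E$. It commutes with $\delta_i$ for $i\in E$.

\begin{lem}\label{lem:restrict}
For all $E\subseteq[n]$ and $l\ge1$, we have $\dim_k\pi_E(W_l)=h_E(l)$.
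\end{lem}

\begin{proof}
The derivations $\partial_i$ with $i\in E$ vanish on $k_E$. So $\pi_E\tau$ fixes $k_E$ and is $k_E$-linear. Choose $g_1,\dots,g_N\in H_l$ forming a basis of the $k_E$-span of $H_l$, where $N=h_E(l)$. The series $\pi_E\tau(g_q)$ then span $\pi_E(W_l)$ over $k$.

Suppose that they are dependent. Take a relation $\sum_qb_q\pi_E\tau(g_q)=0$ over $k$ with the fewest non-zero coefficients, one of which is $1$. For $i\in E$, applying $\delta_i$ gives a relation with coefficients $\partial_ib_q$. This relation is shorter, so it is trivial. Thus each $b_q$ is a rational function of $f_1,\dots,f_n$ that does not depend on $f_i$ for $i\in E$, which means $b_q\in k_E$. Taking constant terms gives $\sum_qb_qg_q=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:model}]
Order $\NN^n$ by declaring $\alpha\prec\beta$ if the last non-zero entry of $\beta-\alpha$ is positive. This is a well-ordering compatible with addition. Every non-zero power series therefore has a lowest term, and the lowest term of a product is the product of the lowest terms. Note also that each $\NN^{[m]}$ is an initial segment of this order.

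For $\alpha\in\NN^n$, let $C_l(\alpha)$ be the set of coefficients of $z^\alpha$ in those series of $W_l$ that have no term below $\alpha$. It is a $k$-subspace of $F$, so its dimension is at most $d$. Define
\[
S_l=\{\alpha\in\NN^n:C_l(\alpha)\ne0\}.
\]
This is the set of lowest exponents of non-zero elements of $W_l$. It is finite and contains $0$. Multiplying series shows that
\begin{equation}\label{eq:mult}
C_l(\alpha)\,C_{l'}(\beta)\subseteq C_{l+l'}(\alpha+\beta),
\end{equation}
and hence $S_l+S_{l'}\subseteq S_{l+l'}$.

We claim that $S_l$ is a down-set. Let $U\in W_l$ have lowest term $cz^\alpha$, and suppose $\alpha_i\ge1$. The lowest term of $\partial U/\partial z_i$ is $\alpha_icz^{\alpha-e_i}$. The series $\partial_iU$ has no term below $\alpha$, and $\alpha-e_i\prec\alpha$. So $\delta_iU$, which lies in $W_l$ by \eqref{eq:delta}, has lowest exponent $\alpha-e_i$. This proves the claim.

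We now bound the coordinate sections of $S_l$ from above. The constant terms of $W_{l_0}$ form the $k$-span of $H_{l_0}$, so $C_{l_0}(0)=F$ by Lemma \ref{lem:hilbert}. Since $F$ is a field, \eqref{eq:mult} gives
\[
C_{l+l_0}(\alpha)=F\qquad\text{for every }\alpha\in S_l.
\]
Fix a basis $c_1,\dots,c_d$ of $F$ over $k$. For each $\alpha\in S_l\cap\NN^E$ and each $q\in[d]$, choose a series in $W_{l+l_0}$ with lowest term $c_qz^\alpha$. Applying $\pi_E$ does not change these lowest terms, so the images are linearly independent over $k$. By Lemma \ref{lem:restrict},
\begin{equation}\label{eq:upper}
d\cdot\#(S_l\cap\NN^E)\le h_E(l+l_0)\qquad\text{for all }E\subseteq[n].
\end{equation}

For $E=[m]$ there is a matching lower bound. Since $\NN^E$ is an initial segment, a series $U$ with $\pi_EU\ne0$ has the same lowest term as $\pi_EU$. Filtering the finite-dimensional space $\pi_E(W_l)$ by lowest exponents, we obtain
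\begin{equation}\label{eq:lower}
h_E(l)=\dim_k\pi_E(W_l)=\sum_{\alpha\in\NN^E}\dim_kC_l(\alpha)\le d\cdot\#(S_l\cap\NN^E).
\end{equation}
By \eqref{eq:hilbert}, \eqref{eq:upper} and \eqref{eq:lower}, the sets $S_l$ satisfy the assumptions of Lemma \ref{lem:limit}, with convergence for $E=[1],\dots,[n]$. That lemma gives the required set $A$. It has non-empty interior because $\vol(A)=w([n])>0$.

It remains to remove the assumptions on $K_1,\dots,K_n,D$. The numbers $w(E)$ do not change if these sets are translated separately or dilated by a common factor. So the lemma holds for all full-dimensional rational polytopes. In general, approximate the sets by such polytopes. The numbers $w(E)$ converge, since $V_n(K_1,\dots,K_n)>0$. The corresponding anti-blocking bodies are uniformly bounded, by the inequalities for $|E|=1$, and the limit of a convergent subsequence has all the required properties.
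\end{proof}

Only one uniform cover was used in Section \ref{sec:proof}. The others give the following extension of Theorem \ref{thm:BT} to mixed volumes.

\begin{cor}\label{cor:cover}
Let $K_1,\dots,K_n,D$ and $w$ be as in Lemma \ref{lem:model}, and let $m\le n$. For every $s$-uniform cover $E_1,\dots,E_r$ of $[m]$,
\[
w([m])^s\le\prod_{j=1}^rw(E_j).
\]
Each of these inequalities is sharp, even under the restriction $K_{m+1}=\dots=K_n=D$.
\end{cor}

\begin{proof}
The inequality follows by applying Theorem \ref{thm:BT} to $P_{[m]}A$. For sharpness take $D$ as in \eqref{eq:example}, with $K_i=[0,e_i]$ for $i\le m$ and $K_i=D$ for $i>m$. By \eqref{eq:lowdim}, the numerator in \eqref{eq:w} equals $|E|!/n!$ for every $E\subseteq[m]$. Hence $w(E)=1$ for all such $E$.
\end{proof}

\begin{rems}\upshape
(i) When $K_1,\dots,K_m$ are coordinate segments and the remaining sets equal $D$, Corollary \ref{cor:cover} is a local Loomis--Whitney inequality for the projections of $D$. Inequalities of this kind were studied in \cite{BGL,AAGJV,ABBC}, and we make no claim of novelty for this case.

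(ii) For $a_1=\dots=a_r=1$, inequality \eqref{eq:problem} with the sharp constant has an elementary second proof. Rescale so that $\vol(D)=1$ and $V_n(L_j,D[n-1])=1$ for all $j$, and put $L=L_1+\dots+L_r$. By multilinearity and the Alexandrov--Fenchel inequality,
\[
r!\,V_n(L_1,\dots,L_r,D[n-r])\le V_n(L[r],D[n-r])\le V_n(L,D[n-1])^r=r^r.
\]
This argument does not extend to higher multiplicities, since $V_n(L_j[a_j],D[n-a_j])$ gives no upper bound on $V_n(L_j,D[n-1])$ when $a_j\ge2$.

(iii) We have not classified the equality cases of \eqref{eq:main}. Equality forces $P_{[m]}A$ to be extremal in Theorem \ref{thm:BT}, but the body $A$ does not determine the original sets.
\end{rems}

\begin{thebibliography}{99}

\bibitem{AAGJV}
D. Alonso-Guti\'errez, S. Artstein-Avidan, B. Gonz\'alez Merino, C. H. Jim\'enez and R. Villa, \emph{Rogers--Shephard and local Loomis--Whitney type inequalities}, Math. Ann. \textbf{374} (2019).

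\bibitem{ABBC}
D. Alonso-Guti\'errez, J. Bernu\'es, S. Brazitikos and A. Carbery, \emph{On affine invariant and local Loomis--Whitney type inequalities}, J. London Math. Soc. \textbf{103} (2021).

\bibitem{ASS}
S. Artstein-Avidan, S. Sadovsky and R. Sanyal, \emph{Geometric inequalities for anti-blocking bodies}, Commun. Contemp. Math. \textbf{25} (2023); arXiv:2008.10394.

\bibitem{Bernstein}
D. N. Bernstein, \emph{The number of roots of a system of equations}, Funct. Anal. Appl. \textbf{9} (1975), 183--185.

\bibitem{BT}
B. Bollob\'as and A. Thomason, \emph{Projections of bodies and hereditary properties of hypergraphs}, Bull. London Math. Soc. \textbf{27} (1995), 417--424.

\bibitem{BGL}
S. Brazitikos, A. Giannopoulos and D.-M. Liakopoulos, \emph{Uniform cover inequalities for the volume of coordinate sections and projections of convex bodies}, Adv. Geom. \textbf{18} (2018); arXiv:1606.03779.

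\bibitem{EKL}
L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem{FL}
M. Fulger and V. Lozovanu, \emph{Infinitesimal successive minima, partial jets and convex geometry}, preprint (2023).

\bibitem{JL}
C. Jiang and Z. Li, \emph{Algebraic reverse Khovanskii--Teissier inequality via Okounkov bodies}, Math. Z. \textbf{305} (2023).

\bibitem{KK}
K. Kaveh and A. G. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012), 925--978.

\bibitem{LM}
R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem{LX}
B. Lehmann and J. Xiao, \emph{Correspondences between convex geometry and complex geometry}, \'Epijournal G\'eom. Alg\'ebrique \textbf{1} (2017).

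\bibitem{Sadovsky}
S. Sadovsky, \emph{Godbersen's conjecture for locally anti-blocking bodies}, arXiv preprint (December 2023).

\bibitem{Schneider}
R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second expanded edition, Cambridge University Press, 2014.

\bibitem{SZ}
I. Soprunov and A. Zvavitch, \emph{Bezout inequality for mixed volumes}, Int. Math. Res. Not. IMRN (2016), 7230--7252.

\bibitem{Xiao}
J. Xiao, \emph{B\'ezout-type inequality in convex geometry}, Int. Math. Res. Not. IMRN (2019), 4950--4965.

\end{thebibliography}

\end{document}
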